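\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}
\makeatletter\let\c@equation\c@thm\makeatother

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\Sh}{\mathfrak{S}}
\newcommand{\ep}{\epsilon}
\newcommand{\bro}{\bar\rho}
\newcommand{\dia}[1]{\langle #1\rangle}
\DeclareMathOperator{\Gal}{Gal}
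\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\st}{st}
\newcommand{\Fr}{\mathrm{Fr}}

\title{The Harris--Venkatesh conjecture with profinite coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Harris and Venkatesh conjectured that the derived Hecke operators on a weight one newform are given, up to one algebraic constant, by the reductions of a Stark unit. The known cases are dihedral. We prove the conjectured identity for every cuspidal newform of weight one, including the tetrahedral, octahedral, and icosahedral ones, with a profinite constant in place of the algebraic one. The method is to compare the obstructions to deforming the nebentypus at two primes. The algebraicity of the constant remains open.
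\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Summary}
In this paper, we prove a reciprocity law relating derived Hecke operators to Stark units. Let $g$ be a cuspidal newform of weight one and level $N$, let $g^*$ be the dual newform, and let $\rho$ be the Artin representation of $g$, with coefficients in a number field $E$. Each prime $q\nmid N$ gives rise to two elements of the finite module $(\Z/q)^\times\otimes\cO_E[1/N]$:
\begin{itemize}
\item $h_q$, the pairing of $g(z)g^*(qz)$ with the Shimura class, which records the action on $g$ of the derived Hecke operator at $q$, and
\item $r_q$, the reduction modulo $q$ of a fixed Stark unit $u$ for $\Ad^0\rho$, evaluated at Frobenius.
\end{itemize}
Harris and Venkatesh conjectured that these are proportional \cite[Conj.\ 3.1]{HV}. In the formulation of \cite[Conj.\ 1.1]{DHRV}, where $6$ is also inverted, the prediction is that
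\begin{equation}\label{eq: conj}
m\,h_q=b\,r_q\quad\text{for all }q,
\end{equation}
for some integer $m\geq1$ and some $b\in\cO_E$.

This combines two assertions. The first is a \emph{reciprocity law}: for each prime $\p$ of $E$, the ratio of the $\p$-components of $h_q$ and $r_q$ does not depend on $q$. The second is \emph{rationality}: the resulting $\p$-adic constants all come from one element of $E$. We prove the first assertion, with no hypothesis on $g$. We do not prove the second.

The conjecture is known for dihedral forms with restricted ramification by Darmon, Harris, Rotger, and Venkatesh \cite{DHRV}, up to sign for further dihedral forms by Lecouturier \cite{Lec}, and for all imaginary dihedral forms by Zhang \cite{Zha}. These proofs use theta series and explicit units, neither of which is available when $g$ is \emph{exotic}, that is, when $\rho$ has projective image $A_4$, $S_4$, or $A_5$. For exotic forms, Marcil has given numerical evidence \cite{Mar}.

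The closest theoretical result that we know is \cite[\S4]{HV}. Working modulo $\p$ at one Taylor--Wiles prime $q$, and under additional hypotheses, Harris and Venkatesh sketch a proof that the vanishing of $h_q$ implies that of $r_q$. We take from them the interpretation of $h_q$ as an obstruction. For Betti cohomology, Venkatesh proves a reciprocity law by patching, under assumptions on the associated Galois representations \cite[\S8]{Ven}. Our argument uses no patching. Its main steps are as follows.
\begin{itemize}
\item Show that a linear relation between $h_q$ and $h_{q'}$ allows $g$ to be lifted to an eigenform over the dual numbers, with nebentypus ramified at $q$ and $q'$.
\item Attach to the lift a Galois pseudorepresentation, which is unramified at the residue characteristic by a theorem of Calegari and Specter \cite{CS}, and compute it on inertia at $q$ and $q'$.
\item Apply Artin reciprocity to the Stark unit to obtain the same linear relation between $r_q$ and $r_{q'}$. Extracting a reciprocity law from a first-order eigenform is in the style of \cite{DDP}.
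\item Treat the primes $q$ with scalar Frobenius, where first-order information does not suffice, by moving $g$ in a family that separates the Frobenius eigenvalues.
\end{itemize}

\subsection{Main results}
Throughout, $g$ is an arbitrary cuspidal newform of weight one. We write $\cO_\p$ for the completion of $\cO_E$ at $\p$.

\begin{thm}\label{thm: main}
There is a finite set $S$ of primes of $E$ such that, for each $\p\notin S$, there is a unique $c_\p\in\cO_\p^\times$ with
\[
h_q=c_\p\, r_q\quad\text{in }(\Z/q)^\times\otimes\cO_\p
\]
for every prime $q\nmid N$.
\end{thm}

Call a prime $q\nmid N$ \emph{regular} if $\rho(\Fr_q)$ has distinct eigenvalues, and \emph{scalar} otherwise. The original conjecture \cite[Conj.\ 3.1]{HV} involves only regular primes. For these we can allow every $\p\nmid N$, including the primes where $\rho$ is residually reducible or $g$ has congruences.

\begin{thm}\label{thm: regular}
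There is an integer $m\geq1$ and, for every $\p\nmid N$, a non-zero $b_\p\in\cO_\p$, such that
\[
m\,h_q=b_\p\,r_q\quad\text{in }(\Z/q)^\times\otimes\cO_\p
\]
for every regular prime $q$. For all but finitely many $\p$, both $m$ and $b_\p$ are units at $\p$.
\end{thm}

In other words, \eqref{eq: conj} holds at all regular primes with $b$ in the profinite completion of $\cO_E[1/N]$. Here is the statement in terms of the derived Hecke operators $T_{q,\lambda}$ of Definition \ref{defn: h}. Let $g^\vee$ be the class in coherent $H^1$ that has the Hecke eigenvalues of $g$ and pairs to $1$ with $g^*$.

\begin{cor}\label{cor: operators}
Let $\p\notin S$ lie over $p$. For all $n\geq1$, all primes $q\nmid N$ with $q\equiv1\pmod{p^n}$, and all homomorphisms $\lambda:(\Z/q)^\times\to\cO_\p/p^n$, we have
\[
T_{q,\lambda}\,g=c_\p\,\lambda(r_q)\,g^\vee.
\]
For a set of primes $q$ of positive density, some $T_{q,\lambda}\,g$ is non-zero modulo $\p$.
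\end{cor}

\begin{rem}
Away from $S$, the Harris--Venkatesh conjecture is now equivalent to the existence of one element of $E$ that equals $c_\p$ for every $\p$. Our method does not address this. It also says nothing about scalar primes $q$ when $\p\in S$. The ``$p$-adic Harris--Venkatesh conjecture'' of \cite{Riv} is a different statement.
\end{rem}

\subsection{Organization of the paper}
Section \ref{sec: invariants} defines $r_q$ and $h_q$ and collects their basic properties. Section \ref{sec: first order} carries out the first-order deformation argument and proves Theorem \ref{thm: regular}. Section \ref{sec: scalar} treats scalar primes and deduces Theorem \ref{thm: main} and Corollary \ref{cor: operators}.

\section{The two invariants and their basic properties}\label{sec: invariants}

Here we make the objects of the introduction precise, beginning on the Galois side.

\subsection{Notation and conventions}
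Let $a_\ell$ be the Hecke eigenvalues of $g$ and $\chi$ its nebentypus. The representation $\rho:G_\Q\to\GL_2(E)$ of \cite{DS} is odd and absolutely irreducible, and the arithmetic Frobenius $\Fr_\ell$ has trace $a_\ell$ and determinant $\chi(\ell)$ for $\ell\nmid N$. Let $L$ be the field cut out by $\rho$. It is totally imaginary and unramified outside $N$. Put $G=\Gal(L/\Q)$ and $e=\#G$, and enlarge $E$ to contain the $e$th roots of unity.

For each $q\nmid N$, order the eigenvalues $\alpha_q,\beta_q$ of $\rho(\Fr_q)$ and put $\delta_q=\alpha_q-\beta_q$. If $q$ is regular, then $\delta_q$ divides $e$. For a finite set $Q$ of primes, we also write $Q$ for their product, and we put $\alpha_Q=\prod_{q\in Q}\alpha_q$ and $\delta_Q=\prod_{q\in Q}\delta_q$.

Let $\p$ be a prime of $E$ over $p\nmid N$, and let $n\geq1$. Write $\cO=\cO_\p$, with uniformizer $\varpi$ and residue field $\F$, and put $k=\cO/p^n$. An \emph{auxiliary prime} is a prime $q\nmid N$ with $q\equiv1\pmod{p^n}$. A homomorphism from $(\Z/q)^\times$ to an $\cO$-module is extended linearly to $(\Z/q)^\times\otimes\cO$. We also view it as a character of $G_\Q$, through the mod $q$ cyclotomic character. We write $\ep$ for an element with $\ep^2=0$.

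\subsection{The Stark unit and the invariant $r_q$}
Identify $\Ad^0\rho$ with its dual using the trace form. By Dirichlet's theorem, $(\cO_L^\times\otimes\Ad^0\rho)^G$ has dimension one over $E$. It is therefore spanned by an element
\[
u=\sum_{\gamma\in G}\gamma(\xi)\otimes\rho(\gamma)B\rho(\gamma)^{-1},
\]
where $\xi\in\cO_L^\times$ and $B\in\cO_E[\rho(G)]$ has trace zero. After replacing $\xi$ by a power, we may assume that $\xi\equiv1$ modulo every prime of $L$ above $N$.

\begin{defn}
For $q\nmid N$, let
\[
r_q=\sum_{\q\mid q}\Nm_\q(\xi)\otimes\tr(B\rho(\Fr_\q))\in(\Z/q)^\times\otimes\cO_E,
\]
where $\q$ runs over the primes of $L$ above $q$ and $\Nm_\q$ is the norm from $\cO_L/\q$ to $\Z/q$.
\end{defn}

Let $\sigma\in G$ generate the subgroup $D$, and let $K=L^D$. The trace pairing of $u$ with $\rho(\sigma)$ is represented by
\[
u_\sigma=\sum_{\gamma\in D\backslash G}\Nm_{L/K}(\gamma\xi)\otimes\tr\big(\rho(\gamma)B\rho(\gamma)^{-1}\rho(\sigma)\big)\in\cO_K^\times\otimes\cO_E.
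\]
If $\Fr_\q=\sigma$, then $r_q$ is the reduction of $u_\sigma$ modulo $\q$. Thus $r_q$ is the reduction of $u$ considered in \cite{DHRV}; that of \cite{HV} differs by a factor of $2$. Since $\tr B=0$, we have $r_q=0$ for scalar $q$.

\begin{lem}\label{lem: artin}
Let $Q$ be a finite set of auxiliary primes, $M$ a finite $\cO$-module, and $\mu_q\in\Hom((\Z/q)^\times,M)$ for $q\in Q$. Suppose that $\phi:G_L\to M$ is a continuous homomorphism, unramified outside $NQ$, with
\[
\phi(s)=\tr(B\rho(\Fr_\q))\,\mu_q(s)
\]
for all $\q\mid q\in Q$ and all $s$ in the inertia group at $\q$. Then $\sum_{q\in Q}\mu_q(r_q)=0$.
\end{lem}

\begin{proof}
By Artin reciprocity, the values of $\phi$ on the local Artin symbols of $\xi$ sum to zero. The infinite places are complex, and $\xi$ is a unit, so only primes above $NQ$ contribute. At a prime above $\ell\mid N$, the unit $\xi$ lies in a pro-$\ell$ group, and $\ell\neq p$. At $\q\mid q$, the symbol of $\xi$ lies in inertia and acts on the $q$th roots of unity by $\Nm_\q(\xi)^{-1}$. The sum is therefore $-\sum_q\mu_q(r_q)$.
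\end{proof}

\begin{lem}\label{lem: chebotarev}
There is a non-zero $b_0\in\cO_E$, independent of $\p$ and $n$, with the following property. For a set of regular auxiliary primes $q$ of positive density, there is a $\lambda:(\Z/q)^\times\to k$ such that $\lambda(r_q)$ divides $b_0$ in $k$.
\end{lem}

\begin{proof}
Since $\rho(G)$ spans $M_2(E)$, there is a $\sigma\in G$ for which $u_\sigma$ is not torsion. Then $\rho(\sigma)$ is not scalar. Choose $j\in\Hom(\cO_K^\times,\Z)$ with $j(u_\sigma)\neq0$, and put $b_0=2j(u_\sigma)$.

Let $L_n=L(\mu_{p^n})$, and let $\Omega$ be obtained from $L_n$ by adjoining the $p^n$th roots of all elements of $\cO_K^\times$. As $L$ is unramified at $p$, we have $\Gal(L_n/K)=D\times(\Z/p^n)^\times$. The central element $(1,-1)$ acts on $\mu_{p^n}$ by $-1$, so $H^1(L_n/K,\mu_{p^n})$ is killed by $2$. Hence so is the kernel of $\cO_K^\times/p^n\to L_n^\times/p^n$. Identify $\mu_{p^n}$ with $\Z/p^n$. By Kummer theory, $\Gal(\Omega/L_n)\subset\Hom(\cO_K^\times,\Z/p^n)$ contains $2j$.

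Each lift of $(\sigma,1)$ to $\Gal(\Omega/K)$ defines a Kummer character of $\cO_K^\times$. We have just seen that two of these characters take values on $u_\sigma$ that differ by $b_0$. So one of the two values divides $b_0$ in $k$. By Chebotarev's theorem, the corresponding lift is the Frobenius of a positive density of degree one primes of $K$. The primes $q$ below them are auxiliary and regular, and we take $\lambda$ to be the $p^n$th power residue symbol.
\end{proof}

\subsection{Modular curves and stabilization}
Let $X=X_1(N)$; note that $N\geq5$. For a finite set $Q$ of auxiliary primes, let $Y_Q=X_1(NQ)$, and let $Z_Q$ be the compact modular curve of level $\Gamma_1(N)\cap\Gamma_0(Q)$. We take these curves over $k$ unless we say otherwise. On each of them, let $\cL=\omega(-\mathrm{cusps})$, and abbreviate $H^i(-,\cL)$ to $H^i(-)$. Serre duality gives a pairing
\[
[\ ,\ ]:H^1(X)\times H^0(X,\omega)\to k.
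\]

The cover $Y_Q\to Z_Q$ is \'etale, with group $\Delta_Q=(\Z/Q)^\times$ acting by diamond operators. This includes the cusps, because their stabilizers in $\Gamma_1(N)$ are unipotent, and a unipotent element of $\Gamma_0(Q)$ lies in $\Gamma_1(Q)$.

Fix $q\in Q$. Write a point of $Z_Q$ as $(\cE,P,C)$, where $C$ is the subgroup of order $q$ and $P$ is the level structure away from $q$. We have the degeneracy maps $z\mapsto z$ and $z\mapsto qz$, and an Atkin--Lehner automorphism:
\begin{gather*}
\pi_1(\cE,P,C)=(\cE,P),\qquad \pi_2(\cE,P,C)=(\cE/C,q^{-1}P),\\
w(\cE,P,C)=(\cE/C,P,\cE[q]/C).
\end{gather*}
Let $\dia q$ denote the diamond operator acting on $P$. Since $q=1$ in $k$, no normalizing factors arise, and the moduli descriptions give
\begin{gather*}
\pi_{2*}\pi_2^*=2,\qquad\pi_{2*}\pi_1^*=T_q,\qquad\pi_1^*\pi_{2*}=U_q+w,\\
w\pi_1^*=\pi_2^*\dia q,\qquad w\pi_2^*=\pi_1^*,\qquad w^2=\dia q.
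\end{gather*}
These relations hold on $H^1$ as well as on $H^0$, since $H^1$ is a quotient of the space of principal parts at the cusps, compatibly with all of the correspondences. They hold for any level structure $P$, and the operators at $q$ commute with those at other primes. Writing $U_q^2-w^2=(U_q+w)U_q-w(U_q+w)$, we deduce that
\begin{gather}
U_q\pi_1^*=\pi_1^*T_q-\pi_2^*\dia q,\qquad U_q\pi_2^*=\pi_1^*,\notag\\
U_q^2-\dia q=\pi_1^*\pi_{2*}U_q-\pi_2^*\dia q\pi_{2*}.\label{eq: old}
\end{gather}
The next lemma follows at once from these formulas.

\begin{lem}\label{lem: stab}
Let $\alpha,\beta$ be units in the coefficient ring, and put $\delta=\alpha-\beta$ and $\st=\pi_1^*-\beta\pi_2^*$.
\begin{enumerate}[label=(\alph*)]
\item If $T_qy=(\alpha+\beta)y$ and $\dia qy=\alpha\beta y$, then $U_q\st(y)=\alpha\st(y)$ and $\pi_{2*}\st(y)=\delta y$. Moreover, $U_q-\beta$ sends $\pi_1^*y$ to $\alpha\st(y)$ and $\pi_2^*y$ to $\st(y)$.
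\item If $U_qz=\alpha z$ and $\dia qz=\alpha\beta z$, then $\delta z=\st(\pi_{2*}z)$.
\end{enumerate}
\end{lem}

Let $\st_Q$ be the composite of the maps $\pi_1^*-\beta_q\pi_2^*$ for $q\in Q$, and let $\Pi_Q$ be the composite of the maps $\pi_{2*}$. Put $g_Q=\st_Q(g)$. This is an eigenform with $U_q$-eigenvalues $\alpha_q$, and it is non-zero modulo $\varpi$.

We will need to isolate $g$ with a loss that does not depend on $\p$, $n$, or $Q$.

\begin{lem}\label{lem: projector}
There is a non-zero $\eta\in\cO_E$, depending only on $g$, with the following property. Given $p$ and any two further primes, there exist
\begin{itemize}
\item a polynomial $t$ over $\cO_E$ in the operators $T_\ell$, for $\ell$ in a finite set $\Sigma$ that avoids these three primes and the divisors of $N$, and
\item a class $y_0\in H^1(X)$ with the same Hecke eigenvalues as $g$,
\end{itemize}
such that $tg=\eta g$, $[y_0,g^*]=\eta$, $tH^0(X)\subset kg$, and $ty=[y,g^*]y_0$ for all $y\in H^1(X)$.
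\end{lem}

\begin{proof}
Over $E$, the space $H^1(X_E,\cL)$ is dual to $M_1(\Gamma_1(N))$, with $T_\ell$ adjoint to $\dia\ell^{-1}T_\ell$. By strong multiplicity one, some polynomial in finitely many $T_\ell$ acts as the projector onto $Eg$ on $H^0$, and as $y\mapsto[y,g^*]g^\vee$ on $H^1$. We may avoid any given finite set of $\ell$, so we can choose four such polynomials with disjoint sets $\Sigma$.

Multiply all four by one integer that clears denominators and kills the torsion in $H^1(X_{\cO_E[1/N]},\cL)$. After a further such multiplication, the required identities hold over $\cO_E[1/N\Sigma]$, with $y_0$ an integral eigenclass mapping to $\eta g^\vee$. They persist over $k$ when $p\notin\Sigma$. Indeed, $H^1$ commutes with base change, and the failure of base change for $H^0$ is measured by the torsion in $H^1$. One of the four sets avoids any three given primes.
\end{proof}

When $Q$ is disjoint from $\Sigma$, put
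\[
t_Q=t\prod_{q\in Q}(U_q-\beta_q)(U_q^2-\dia q).
\]
By \eqref{eq: old}, the factors $U_q^2-\dia q$ send every class to a sum of pullbacks from $X$. Lemmas \ref{lem: projector} and \ref{lem: stab}(a) then give
\begin{equation}\label{eq: tQ}
t_QH^0(Z_Q)\subset k\,g_Q,\qquad t_QH^1(Z_Q)\subset k\,\st_Q(y_0),\qquad t_Qg_Q=\eta\alpha_Q\delta_Q^2\,g_Q.
\end{equation}

\subsection{The Shimura class and the invariant $h_q$}
Let $\lambda=\sum_{q\in Q}\lambda_q$ be a homomorphism $\Delta_Q\to k$. Pushing out the torsor $Y_Q\to Z_Q$ along $\lambda$ gives the \emph{Shimura class} $\Sh_\lambda\in H^1(Z_Q,\cO_{Z_Q})$. It is linear in $\lambda$.

\begin{lem}\label{lem: shimura}
The Shimura class has the following properties.
\begin{enumerate}[label=(\alph*)]
\item Cup product with $\Sh_\lambda$ commutes with $T_\ell$ for $\ell\nmid NQp$, with the diamond operators, and with $U_q$ for $q\in Q$. If $\lambda_q=0$, it also commutes with the maps $\pi_i^*$ and $\pi_{i*}$ at $q$.
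\item For $F\in H^0(Z_Q)$, we have $\Sh_\lambda\cup F=0$ if and only if there is an $F'\in H^0(Y_Q)$ with $\dia dF'=F'+\lambda(d)F$ for all $d\in\Delta_Q$.
\item If $Q=\{q\}$, then $\pi_{2*}\Sh_\lambda=0$ in $H^1(X,\cO_X)$.
\end{enumerate}
\end{lem}

\begin{proof}
In each correspondence in (a), the isogeny is injective on the relevant subgroup $C$. It therefore identifies the two pullbacks of the torsor of generators of $C$, and (a) follows from the projection formula.

For (b), the Hochschild--Serre sequence gives an injection $H^1(\Delta_Q,H^0(Y_Q))\to H^1(Z_Q)$. Up to sign, it sends the cocycle $d\mapsto\lambda(d)F$ to $\Sh_\lambda\cup F$.

Part (c) is proved as in \cite[\S4]{HV}. The trace can be computed on the \'etale class over $\Z[1/Nq]$, and that class is determined by its restriction to the open modular curve. There, the trace is the transfer to $\GL_2(\F_q)$ of a character of a Borel subgroup. Since $q\geq3$, the transfer factors through the determinant. By the Weil pairing, the trace is pulled back from $\Spec\Z[1/Nq]$. So its image in coherent cohomology comes from $H^1(\Spec k,\cO)=0$.
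\end{proof}

\begin{defn}\label{defn: h}
For an auxiliary prime $q$ and $\lambda:(\Z/q)^\times\to k$, the \emph{derived Hecke operator} is
\[
T_{q,\lambda}:H^0(X)\to H^1(X),\qquad T_{q,\lambda}F=\pi_{2*}(\Sh_\lambda\cup\pi_1^*F).
\]
Let $h_q\in(\Z/q)^\times\otimes\cO_E[1/N]$ be the element such that $\lambda(h_q)=[T_{q,\lambda}\,g,g^*]$ for all $\p\nmid N$, all $n$ with $p^n\mid q-1$, and all $\lambda$.
\end{defn}

By the projection formula, $\lambda(h_q)$ is the pairing of $\Sh_\lambda$ with $g(z)g^*(qz)$, as in \cite{DHRV}. Lemma \ref{lem: shimura}(c) gives $\pi_{2*}(\Sh_{\lambda_q}\cup\pi_2^*g)=0$. Together with Lemmas \ref{lem: shimura}(a) and \ref{lem: stab}(a), this yields
\begin{equation}\label{eq: push}
\Pi_Q(\Sh_\lambda\cup g_Q)=\sum_{q\in Q}\delta_{Q\smallsetminus q}\,T_{q,\lambda_q}\,g.
\end{equation}

\section{First-order eigenforms and reciprocity}\label{sec: first order}

Our goal in this section is to transfer linear relations from the $h_q$ to the $r_q$. Let $\bT_Q$ be the $\cO$-algebra of endomorphisms of $H^0(Y_Q)$ generated by the $T_\ell$ for $\ell\nmid NQp$, the diamond operators, and the $U_q$ for $q\in Q$. It also acts on $H^0(Y_Q,\cL\otimes A)$ for any finite $k$-algebra $A$, because $A$ embeds in a free $k$-module.

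\subsection{Constructing eigensystems over the dual numbers}
We first explain how to turn a lift of an eigenform into a lift of its eigenvalues.

\begin{lem}\label{lem: derivation}
Let $A$ be a finite local $k$-algebra. Let $F\in H^0(Y_Q,\cL\otimes A)$ be an eigenform, with eigenvalues $a:\bT_Q\to A$, that is non-zero modulo the maximal ideal of $A$. Write $\kappa(d)=a(\dia d)$ for $d\in\Delta_Q$. Suppose that
\begin{itemize}
\item there are $\nu\in\Hom(\Delta_Q,A)$ and a form $F'$ with $\dia dF'=\kappa(d)(F'+\nu(d)F)$ for all $d\in\Delta_Q$, and
\item there is a $t'\in\bT_Q\otimes A$ that maps every form on which $\Delta_Q$ acts by $\kappa$ into $AF$.
\end{itemize}
Then $a$ lifts to a homomorphism $\bT_Q\to A[\ep]$ sending $\dia d$ to $\kappa(d)(1+\ep\,a(t')\nu(d))$ for all $d\in\Delta_Q$.
\end{lem}

\begin{proof}
The module $AF$ is free of rank one. For $T\in\bT_Q$, the group $\Delta_Q$ acts by $\kappa$ on $(T-a(T))F'$. So there is a unique $a'(T)\in A$ with
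\[
t'(T-a(T))F'=a'(T)F.
\]
The identity $T_1T_2-a(T_1T_2)=T_2(T_1-a(T_1))+a(T_1)(T_2-a(T_2))$ shows that $a'$ is a derivation. The homomorphism $a+\ep a'$ has the required property.
\end{proof}

\begin{prop}\label{prop: lift}
Let $Q$ consist of one or two regular auxiliary primes, and suppose that $\sum_{q\in Q}\lambda_q(h_q)=0$. Then the eigenvalues of $g_Q$ lift to a homomorphism $\bT_Q\to k[\ep]$ that sends $\dia d$ to $1+\ep\nu(d)$ for $d\in\Delta_Q$, where
\[
\nu_q=\eta^2\alpha_Q\delta_Q^3\,\delta_q\lambda_q.
\]
\end{prop}

\begin{proof}
Choose $t$ with $\Sigma$ disjoint from $Q$. Put $\lambda'=\sum_q\delta_q\lambda_q$ and $z=\Sh_{\lambda'}\cup g_Q$. By Lemma \ref{lem: shimura}(a), $z$ has the same Hecke eigenvalues as $g_Q$. By \eqref{eq: push},
\[
[\Pi_Qz,g^*]=\delta_Q\sum_q\lambda_q(h_q)=0.
\]
Hence $\eta\,\Pi_Qz=t\,\Pi_Qz=0$ by Lemma \ref{lem: projector}. Applying Lemma \ref{lem: stab}(b) at each $q\in Q$ gives $\delta_Qz=\st_Q(\Pi_Qz)$, so $\eta\delta_Qz=0$.

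By Lemma \ref{lem: shimura}(b), there is an $F'$ with $\dia dF'=F'+\eta\delta_Q\lambda'(d)g_Q$. Now apply Lemma \ref{lem: derivation} with $t'=t_Q$, using \eqref{eq: tQ}.
\end{proof}

\subsection{The Galois pseudorepresentation and its local properties}
We use two-dimensional determinants in the sense of \cite{Che}, recorded as pairs $(\tau,\det)$, with the trace $\tau$ extended linearly to the group ring. The relations in (c) below are analogous to the ordinary condition imposed at $p$ in \cite{CS}.

\begin{prop}\label{prop: galois}
Let $Q$ be a finite set of auxiliary primes. There is a continuous determinant $(\tau,\det)$ of $G_\Q$ over $\bT_Q$, with $\tau(\Fr_\ell)=T_\ell$ and $\det(\Fr_\ell)=\dia\ell$ for $\ell\nmid NQp$, that has the following properties.
\begin{enumerate}[label=(\alph*)]
\item It is unramified outside $NQ$. In particular, it is unramified at $p$.
\item For any $x_1,\dots,x_5,y_1,\dots,y_5\in\cO[G_\Q]$, the $5\times5$ matrix $(\tau(x_iy_j))$ has determinant zero.
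\item Let $q\in Q$. Let $s$ be an inertia element and $\varphi$ a Frobenius element in a decomposition group at $q$. Then, for all $\sigma\in G_\Q$,
\[
\tau\big((s-\det s)(\varphi-U_q)\sigma\big)=0,\qquad\tau\big((U_q\varphi-\det\varphi)(s-1)\sigma\big)=0.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Calegari and Specter \cite[Thm.\ 1.1]{CS} prove that, for any $p$ and any level $N'\geq5$ prime to $p$, the Hecke algebra of $H^0(X_1(N'),\omega\otimes E_\p/\cO)$ carries a determinant that is unramified outside $N'$ and has the stated values on Frobenius elements. Take $N'=NQ$ and restrict to $H^0(Y_Q)$. By Chebotarev's theorem, the values lie in $\bT_Q$. This gives existence and (a).

Let $v=2(p-1)p^{n-1}$. A power of the Hasse invariant lifts to a form of weight $v$ over $k$ with Fourier expansion $1$. Multiplication by it embeds $H^0(Y_Q)$, equivariantly, in the cusp forms of weight $1+v$ over $k$, all of which lift to characteristic zero. So $\bT_Q$ is a quotient of the corresponding Hecke algebra of $S_{1+v}(\Gamma_1(NQ),\cO)$, compatibly with determinants. It suffices to check (b) and (c) on the part of this space belonging to each newform $f$.

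Part (b) holds because $2\times2$ matrices form a space of dimension $4$. If $q$ does not divide the level of $f$, then $\rho_f(s)=1$ and (c) is clear. Otherwise $q$ divides it exactly once, and $U_q$ acts by the scalar $a_q(f)$. By local-global compatibility \cite{Car}, the decomposition group preserves a line $V'$ in $\rho_f$, and the quotient is unramified with $\varphi$ acting by $a_q(f)$. Thus $\varphi-a_q(f)$ and $s-1$ both map $\rho_f$ into $V'$. The line $V'$ is killed by $s-\det s$ and by $a_q(f)\varphi-\det\varphi$. This proves (c).
\end{proof}

\subsection{The reciprocity law}
Fix $\gamma_1,\dots,\gamma_4\in G_\Q$ whose images under $\rho$ form a basis of $M_2(E)$. Put $\fd=\det(\tr\rho(\gamma_i\gamma_j))$, a non-zero element of $\cO_E$.

\begin{prop}\label{prop: reciprocity}
Let $Q$ be a finite set of regular auxiliary primes. Suppose that the eigenvalues of $g_Q$ lift to a homomorphism $\bT_Q\to k[\ep]$ sending $\dia d$ to $1+\ep\nu(d)$ for $d\in\Delta_Q$. Then
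\[
\fd\sum_{q\in Q}\delta_{Q\smallsetminus q}\,\nu_q(r_q)=0.
\]
\end{prop}

\begin{proof}
Write the image of $\tau$ as $\tr\rho+\ep\tau'$. Let $\mathcal A=\cO[\rho(G)]$, and let $J$ be the kernel of $\rho:\cO[G_\Q]\to\mathcal A$.

\smallskip\noindent\textbf{A homomorphism on $G_L$.} For $x,y\in J$, apply Proposition \ref{prop: galois}(b) to $(\gamma_1,\dots,\gamma_4,x)$ and $(\gamma_1,\dots,\gamma_4,y)$. The last row and column of the matrix are divisible by $\ep$, so its determinant is $\ep\,\fd\,\tau'(xy)$. Hence $\fd\tau'$ vanishes on $J^2$. For $s\in G_L$ and $M\in\mathcal A$, we can therefore define
\[
c(s,M)=\fd\,\tau'\big((s-1)\tilde M\big),
\]
where $\tilde M$ is any lift of $M$ to $\cO[G_\Q]$. This is linear in $M$. It is additive in $s$, because $(s_1-1)(s_2-1)\in J^2$. As a function of $s$, it is continuous and unramified outside $NQ$. Since $\tau'$ is central,
\[
c(\sigma s\sigma^{-1},M)=c\big(s,\rho(\sigma)^{-1}M\rho(\sigma)\big)\qquad(\sigma\in G_\Q).
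\]

\smallskip\noindent\textbf{Its restriction to inertia.} Let $\q\mid q\in Q$, let $s$ be an inertia element at $\q$, and put $\Phi=\rho(\Fr_\q)$. We have $\det s=1+\ep\nu_q(s)$. The coefficients of $\ep$ in Proposition \ref{prop: galois}(c) give
\[
c(s,(\Phi-\alpha_q)M)=\fd\,\nu_q(s)\tr((\Phi-\alpha_q)M),\qquad c(s,M(\Phi-\beta_q))=0.
\]
Frobenius acts on the pro-$p$ quotient of inertia by $q$, and $q=1$ in $k$. So $c(s,\Phi M)=c(s,M\Phi)$, and hence $c(s,(\Phi-\beta_q)M)=0$. Subtracting the first relation from this one and taking $M=B$, we find
\[
\delta_q\,c(s,B)=-\fd\,\nu_q(s)\tr(B\Phi).
\]

The proposition now follows from Lemma \ref{lem: artin}, applied to $\phi=\delta_Q\,c(-,B)$.
\end{proof}

Put $m_0=\fd\eta^2e^8$, which depends only on $g$. Since $\delta_Q^4$ divides $e^8$ when $\#Q\leq2$, Propositions \ref{prop: lift} and \ref{prop: reciprocity} combine as follows.

\begin{cor}\label{cor: relations}
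Let $Q$ consist of one or two regular auxiliary primes. If $\sum_{q\in Q}\lambda_q(h_q)=0$, then $m_0\sum_{q\in Q}\lambda_q(r_q)=0$.
\end{cor}

\subsection{Deducing the theorem for regular primes}\label{subsec: deduce regular}

\begin{proof}[Proof of Theorem \ref{thm: regular}]
Fix $\p\nmid N$. For each $n$, choose $(q_n,\lambda_n)$ as in Lemma \ref{lem: chebotarev}, and put
\[
R_n=\lambda_n(r_{q_n}),\qquad H_n=\lambda_n(h_{q_n})\qquad\text{in }\cO/p^n.
\]
Then $R_n$ divides $b_0$. Corollary \ref{cor: relations}, applied to the multiples of $\lambda_n$, shows that the annihilator of $H_n$ kills $m_0R_n$. So $H_n$ divides $m_0b_0$. Along a subsequence, $R_n$ and $H_n$ converge to elements $R,H\in\cO$ with $R\mid b_0$ and $H\mid m_0b_0$. In particular, $R$ and $H$ are non-zero.

Now let $q$ be regular, let $p^j$ be the exact power of $p$ dividing $q-1$, and suppose $j\geq1$. Let $\lambda:(\Z/q)^\times\to\cO/p^j$. For $n\geq j$, consider the homomorphism
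\[
H_n\lambda-\lambda(h_q)\lambda_n:\Delta_{\{q,q_n\}}\to\cO/p^j.
\]
It satisfies the hypothesis of Corollary \ref{cor: relations}, also when $q=q_n$. Therefore
\[
m_0H_n\lambda(r_q)=m_0R_n\lambda(h_q).
\]
Passing to the limit and varying $\lambda$, we obtain $m_0R\,h_q=m_0H\,r_q$ in $(\Z/q)^\times\otimes\cO$.

Let $m\geq1$ be an integer divisible by $m_0b_0$, and put $b_\p=mH/R$. Then $b_\p\in\cO$ and $mh_q=b_\p r_q$. If $\p\nmid m$, then $H$ and $R$ are units, and so is $b_\p$.
\end{proof}

\section{Scalar primes}\label{sec: scalar}

When $q$ is scalar, we have $r_q=0$ and must show that $h_q=0$. The argument of Section \ref{sec: first order} loses several factors of $\delta_q$, which is now zero. We will run it over $k[x]/(x^5)$, for a deformation of $g$ in which $\delta_q$ becomes a unit multiple of $x$. There, the loss can be afforded.

\subsection{Choice of auxiliary level}
Let $S$ be the set of primes of $E$ that divide $30Nm$ or the order of the ray class group of $L$ modulo the product of the primes above $N$. Here $m$ is as in \S\ref{subsec: deduce regular}. In this section, we assume that $\p\notin S$. Then $p\geq7$, and $e$, $\eta$, and $b_0$ are units at $\p$. The reduction $\bro$ of $\rho$ is absolutely irreducible, and remains so over $\Q(\mu_p)$, because $L$ is unramified at $p$.

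Fix a scalar auxiliary prime $q$. By Lemma \ref{lem: chebotarev} and Theorem \ref{thm: regular}, there are a regular auxiliary prime $q_1$ and a $\lambda_1:(\Z/q_1)^\times\to k$ such that $\lambda_1(r_{q_1})$ and $\lambda_1(h_{q_1})$ are units. Choose $t$ with $q,q_1\notin\Sigma$.

\begin{lem}\label{lem: direction}
There are a set $Q=\{q_1,\dots,q_r\}$ of regular auxiliary primes, disjoint from $\Sigma$, and a class $\bar c\in H^1(G_\Q,\Ad^0\bro)$, unramified outside $NQ$, with $\bar c(\Fr_q)=\mathrm{diag}(1,-1)$.
\end{lem}

\begin{proof}
Since $\bro(\Fr_q)$ is scalar, evaluation at $\Fr_q$ identifies the unramified classes at $q$ with $\Ad^0\bro$. By Poitou--Tate duality, the classes unramified outside $NQ$ surject onto this group provided that no non-zero class in $H^1(G_\Q,\Ad^0\bro(1))$ is both unramified outside $Npq$ and locally trivial at $Q$. The classes unramified outside $Npq$ form a finite group. By the standard construction of Taylor--Wiles primes \cite[proof of Thm.\ 2.49]{DDT}, each non-zero one is locally non-trivial at infinitely many regular auxiliary primes. So a suitable $Q$ exists.
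\end{proof}

\subsection{Forms and deformations at level $Q$}
Let $\Delta$ be the maximal $p$-power quotient of $\Delta_Q$, and let $\Lambda=k[\Delta]$, with augmentation ideal $I$. Let $A$ be a finite local $k$-algebra with residue field $\F$, and let $\kappa:\Delta\to A^\times$ be a character. We write $f(\kappa)\in A$ for the image of an element $f\in\Lambda$. For $\mu\in\Hom(\Delta,A)$, define $\partial_\mu f(\kappa)$ by
\[
f(\kappa\cdot(1+\ep\mu))=f(\kappa)+\ep\,\partial_\mu f(\kappa).
\]

Let $\cL_\kappa$ be the sheaf on $Z_Q$ of sections of $\cL\otimes A$ on $Y_Q$ on which $\Delta_Q$ acts by $\kappa$. Let $\n$ be the maximal ideal of $g_Q$ in the algebra generated by the $T_\ell$ for $\ell\nmid NQpq$, the diamond operators, and the $U_{q_i}$. Put $H^i(\kappa)=H^i(Z_Q,\cL_\kappa)_\n$. We describe these groups by a two-term complex, as in \cite{CG} and \cite[\S4]{HV}.

\begin{lem}\label{lem: complex}
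There is an $f\in I$ such that $H^0(\kappa)$ and $H^1(\kappa)$ are the kernel and cokernel of $f(\kappa):A\to A$, functorially in $(A,\kappa)$. If $f(\kappa)=0$, then cup product with $\Sh_\mu$ is multiplication by $\pm\partial_\mu f(\kappa)$. Moreover, $\partial_{\lambda_1}f(\kappa)$ is a unit.
\end{lem}

\begin{proof}
The operator $t_Q$ is not in $\n$. By \eqref{eq: tQ}, the localizations $H^0(Z_Q)_\n$ and $H^1(Z_Q)_\n$ are generated by $g_Q$ and $\st_Q(y_0)$. Both are free of rank one over $k$, since $\Pi_Q\st_Q(y_0)=\delta_Qy_0$ pairs to a unit with $g^*$.

The $\Delta$-cover of $Z_Q$ is \'etale. So its cohomology with coefficients in $\cL$ is a perfect complex of $\Lambda$-modules in degrees $0$ and $1$, whose base change along $\kappa$ computes the cohomology of $\cL_\kappa$. The localization at $\n$ is a direct summand. By the previous paragraph, its minimal model is $[\Lambda\xrightarrow{f}\Lambda]$ with $f\in I$.

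Up to sign, cup product with $\Sh_\mu$ is the connecting map of
\[
0\to\cL_\kappa\to\cL_{\kappa\cdot(1+\ep\mu)}\to\cL_\kappa\to0.
\]
This gives the second claim. The last claim can be checked for $A=k$ and $\kappa=1$. There it follows from \eqref{eq: push}, since $\lambda_1(h_{q_1})$ is a unit.
\end{proof}

Any deformation of $\bro$ restricts, on a decomposition group at $q_i$, to a sum of characters $\psi_{\alpha,i}\oplus\psi_{\beta,i}$ lifting the two eigenvalues \cite[Lem.\ 2.44]{DDT}. Let $\mathcal R$ be the universal $k$-algebra for deformations of $\bro$ that are unramified outside $NQ$ and have every $\psi_{\alpha,i}$ unramified. The restrictions of the $\psi_{\beta,i}$ to inertia make $\mathcal R$ a $\Lambda$-algebra.

A homomorphism $\bT_Q\to A$ lifting the residual eigenvalues of $g_Q$ gives such a deformation. Indeed, its determinant comes from a representation \cite[Thm.\ 2.22]{Che}, and the group ring surjects onto $M_2(A)$. So the relations of Proposition \ref{prop: galois}(c) become identities of matrices. The second of them shows that $\psi_{\alpha,i}$ is unramified, since $\delta_{q_i}$ is a unit. It follows that $\Delta$ acts through the nebentypus.

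\begin{lem}\label{lem: R}
We have $\mathcal R=\Lambda/(f)$.
\end{lem}

\begin{proof}
A tangent vector of $\mathcal R/(\varpi,I)$ is a class in $H^1(G_\Q,\Ad\bro)$ that is unramified outside $N$. Its restriction to $G_L$ vanishes by our assumption on the ray class group, so it vanishes because $p\nmid e$. Hence $\mathcal R=\Lambda/\mathfrak j$ for an ideal $\mathfrak j$. For the tautological character $\kappa$ with values in $\Lambda/(f)$, the module $H^0(\kappa)$ is free of rank one. Its eigenvalues give a $\Lambda$-algebra map $\mathcal R\to\Lambda/(f)$, so $\mathfrak j\subset(f)$.

Let $\theta:\Lambda\to\F[\ep]$ be given by $1+\ep\lambda_1$. We claim that $\theta(\mathfrak j)\neq0$. Otherwise, there is a deformation $(1+\ep c)\bro$ that is unramified outside $Nq_1$ and satisfies
\[
c(s)=-\delta_{q_1}^{-1}\lambda_1(s)\,\big(\bro(\Fr_\q)-\alpha_{q_1}\big)
\]
on inertia at each $\q\mid q_1$. Lemma \ref{lem: artin}, applied to $\tr(c(-)B)$, gives $\lambda_1(r_{q_1})\equiv0\pmod\varpi$. This contradicts the choice of $\lambda_1$.

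So $\mathfrak j$ contains some $fb$ with $\theta(fb)\neq0$. As $\theta(f)\in\ep\F$, the element $b$ is a unit. Hence $\mathfrak j=(f)$.
\end{proof}

\subsection{A family that separates the eigenvalues}
From now on, $A=k[x]/(x^5)$.

\begin{lem}\label{lem: family}
There is a character $\kappa:\Delta\to1+xA$ with $f(\kappa)=0$ such that, in the corresponding deformation $\rho_A$, the matrix $\Phi=\rho_A(\Fr_q)$ has characteristic polynomial $(T-\alpha)(T-\beta)$ with
\[
\Phi-\alpha\in xM_2(A)\qquad\text{and}\qquad\delta:=\alpha-\beta\in xA^\times.
\]
\end{lem}

\begin{proof}
Twist the deformation $(1+\ep\bar c)\bro$ of Lemma \ref{lem: direction} by a character $\Delta\to1+\ep\F$ so that each $\psi_{\alpha,i}$ becomes unramified. This changes $\bar c(\Fr_q)$ by a scalar, and it gives a homomorphism $\Lambda/(f)=\mathcal R\to\F[\ep]$.

Since $p\geq7$ and $p^n\mid q_i-1$, we have
\[
\Lambda/I^5=k[x_1,\dots,x_r]/(x_1,\dots,x_r)^5,
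\]
where $1+x_i$ generates the factor of $\Delta$ at $q_i$. By Lemma \ref{lem: complex}, the coefficient of $x_1$ in $f$ is a unit. So we may lift the images of $x_2,\dots,x_r$ to $xA$, and then solve $f=0$ for $x_1\in xA$. This gives a map $\mathcal R\to A$ lifting the map to $\F[\ep]=A/(\varpi,x^2)$.

Modulo $x$, the resulting deformation is $\rho$ modulo $p^n$. Thus $\Phi=\alpha_q(1+x\Psi)$, where $\Psi$ has distinct eigenvalues modulo the maximal ideal of $A$. By Hensel's lemma, the characteristic polynomial of $\Psi$ splits, with roots whose difference is a unit. The lemma follows.
\end{proof}

\begin{prop}\label{prop: scalar}
We have $T_{q,\lambda}\,g=0$ for every $\lambda:(\Z/q)^\times\to k$.
\end{prop}

\begin{proof}
By Lemma \ref{lem: complex}, $H^0(\kappa)$ and $H^1(\kappa)$ are free of rank one over $A$. Choose a generator $g_A$ of $H^0(\kappa)$ that lifts $g_Q$. It is an eigenform with representation $\rho_A$, so $T_q$ acts on it by $\alpha+\beta$ and $\dia q$ acts by $\alpha\beta$. The class $y_A=\Sh_{\lambda_1}\cup g_A$ generates $H^1(\kappa)$. Define $h\in A$ by
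\[
\pi_{2*}(\Sh_\lambda\cup\pi_1^*g_A)=h\,y_A,
\]
where $\pi_1$ and $\pi_2$ are the degeneracy maps at $q$. Reducing this equation modulo $x$ and applying $\Pi_Q$ turns its left side into $\delta_QT_{q,\lambda}\,g$. So it suffices to show that $h\in xA$.

\smallskip\noindent\textbf{An unobstructed direction.} We repeat the proof of Proposition \ref{prop: lift} at level $Qq$, with coefficients in $\cL_\kappa$. The correspondences at $q$ commute with $\Delta_Q$, so \eqref{eq: old} and Lemmas \ref{lem: stab} and \ref{lem: shimura} apply to this sheaf. Put
\[
F=\pi_1^*g_A-\beta\pi_2^*g_A,\qquad z=\Sh_{\delta\lambda-h\lambda_1}\cup F.
\]
As in \eqref{eq: push}, we have $\pi_{2*}z=\delta\cdot hy_A-h\cdot\delta y_A=0$. Lemma \ref{lem: stab}(b) gives $\delta z=0$. So there is a form $F'$ on $Y_{Qq}$ with
\[
\dia dF'=\kappa(d)\big(F'+(\delta^2\lambda-\delta h\lambda_1)(d)\,F\big)\qquad(d\in\Delta_{Qq}).
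\]

Let $t'$ be the product of $(U_q-\beta)(U_q^2-\dia q)$ and the idempotent that localizes at $\n$. By \eqref{eq: old} and Lemma \ref{lem: stab}(a), it maps $H^0(Z_{Qq},\cL_\kappa)$ into $AF$ and acts on $F$ by $\alpha\delta^2$. Lemma \ref{lem: derivation} now gives a homomorphism $\bT_{Qq}\to A[\ep]$. Hence we have a representation $\tilde\rho=(1+\ep c)\rho_A$, unramified outside $NQq$, whose nebentypus on $\Delta_{Qq}$ is
\begin{equation}\label{eq: nebentypus}
\kappa\cdot\big(1+\ep\alpha(\delta^4\lambda-\delta^3h\lambda_1)\big).
\end{equation}

\smallskip\noindent\textbf{The ramification at $q$ disappears modulo $x^4$.} Let $s$ be an inertia element at $q$. Since $\rho_A$ is unramified at $q$, the matrix form of Proposition \ref{prop: galois}(c) reads
\[
c(s)(\Phi-\alpha)=\alpha\delta^4\lambda(s)(\Phi-\alpha),\qquad(\Phi-\beta)c(s)=0.
\]
The right side of the first equation lies in $x^5M_2(A)=0$. Also, $c(s)$ commutes with $\Phi$, because $q=1$ in $A$. Subtracting the two equations gives $\delta\,c(s)=0$. Therefore $c(s)\in x^4M_2(A)$.

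\smallskip\noindent\textbf{Conclusion.} Modulo $x^4$, the representation $\tilde\rho$ is unramified outside $NQ$. As before Lemma \ref{lem: R}, its characters $\psi_{\alpha,i}$ are unramified. So it is classified by a map $\mathcal R\to(A/x^4)[\ep]$. By Lemma \ref{lem: R}, the element $f$ vanishes on the character \eqref{eq: nebentypus} modulo $x^4$. This says that
\[
\alpha\delta^3h\,\partial_{\lambda_1}f(\kappa)\in x^4A.
\]
Since $\alpha$ and $\partial_{\lambda_1}f(\kappa)$ are units and $\delta\in xA^\times$, we get $x^3h\in x^4A$. Hence $h\in xA$.
\end{proof}

\subsection{Deducing the main theorem}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $\p\notin S$, and put $c_\p=b_\p/m$, which is a unit by \S\ref{subsec: deduce regular}. For regular $q$, the identity $h_q=c_\p r_q$ is Theorem \ref{thm: regular}. For scalar $q$, we have $r_q=0$, and the $\p$-component of $h_q$ vanishes by Proposition \ref{prop: scalar}. Finally, Lemma \ref{lem: chebotarev} provides, for every $n$, a pair $(q,\lambda)$ for which $\lambda(r_q)$ is a unit in $\cO/p^n$. So $c_\p$ is unique.
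\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: operators}]
Choose $t$ with $q\notin\Sigma$. Since $\eta$ is a unit at $\p$, the class $g^\vee=\eta^{-1}y_0$ is defined over $k$. By Lemma \ref{lem: shimura}(a), $t$ acts on $T_{q,\lambda}\,g$ by $\eta$. Lemma \ref{lem: projector} and Theorem \ref{thm: main} then give
\[
T_{q,\lambda}\,g=\lambda(h_q)\,g^\vee=c_\p\,\lambda(r_q)\,g^\vee.
\]
The density statement follows from Lemma \ref{lem: chebotarev} with $n=1$.
\end{proof}

\end{document}
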